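\documentclass[11pt,letterpaper]{article}
\usepackage{times}
\usepackage{amsmath,amsfonts,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newcommand{\remark}[1][Remark]{\vspace{1ex} \noindent \textbf{#1: }}
\newcommand{\bpf}[1][Proof]{{\noindent {\sc #1: }}}
\newcommand{\epf}{{{\hspace{4 ex} $\Box$ \smallskip}}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\X}{\mathbb{X}}
\newcommand{\E}{\mathsf E}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ONE}{\mathbf{1}}
\newcommand{\ip}[2]{\langle#1,#2\rangle}

\title{A Stone--Weierstrass Theorem for the Euler Nonlinearity and Unique
Ergodicity of the Stochastic Navier--Stokes Equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
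We ask which additive noises make the two-dimensional Navier--Stokes equation
on a torus uniquely ergodic at every viscosity. H\"ormander's condition for
this equation involves infinitely many brackets. We show that finitely many
suffice to certify exponential mixing: it is enough that the brackets can move
any two fluid particles independently, also infinitesimally close ones, and
that sufficiently many brackets are linearly independent. For analytic noise
this criterion is equivalent to density of the brackets. It is stable under
smooth perturbations of the noise, and it holds for an open and dense set of
profiles multiplying a single Brownian motion. For noises made of finitely
many, arbitrarily correlated Fourier modes we decide it completely, and we
prove exponential mixing within the symmetry class of the noise.
\end{abstract}

\section{Introduction}

The subject of this paper is the vorticity equation
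\begin{equation}\label{sns}
 d\omega=\big(\nu\Delta\omega-u_\omega\cdot\nabla\omega\big)\,dt+\sum_{j=1}^m g_j\,dW_j(t)
\end{equation}
on a flat two-dimensional torus. Here $u_\omega$ is the velocity field with
vorticity $\omega$, the profiles $g_j$ are smooth functions of mean zero, and
$W=(W_1,\dots,W_m)$ is a standard Wiener process. We want to know for which
$g=(g_1,\dots,g_m)$ the stationary solution is unique, however small the
viscosity $\nu>0$ is.

Bakhtin and Mattingly \cite{BM05}, following \cite{EMS01}, obtain uniqueness by
reducing \eqref{sns} to an elliptic equation with memory; see also
\cite{KS00,BKL01}. The reduction needs noise on all determining modes, and their
number grows as $\nu\to0$. Hairer and Mattingly \cite{HM06,HM08,HM11}, building
on \cite{EM01,MP06,BM07}, replaced ellipticity by a H\"ormander condition which
does not involve $\nu$. It asks that the smallest linear space $V(g)$ which
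contains the $g_j$ and is closed under the symmetrized nonlinearity be dense.
Closely related saturation conditions govern controllability
\cite{AS05,AS08}.

The difficulty is to decide whether $V(g)$ is dense. When sines and cosines are
forced independently, this is an induction on wave vectors, carried out in
\cite{HM06}. Such an induction needs exact identities at each of infinitely many
steps. It breaks down if the forced modes are correlated or slightly deformed.
Genericity arguments \cite{AS08} do not decide a given example. Recent preprints
obtain mixing or controllability with localized forces, or with one scalar
control \cite{LXZ26,P1,P2,P3}. To our knowledge it has remained unknown whether
even the four-mode example of \cite{HM06} stays uniquely ergodic at all
viscosities under every small smooth perturbation of its profiles.

For a pointwise polynomial nonlinearity the brackets are products of functions,
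as was observed in \cite{BM07}, and the classical Stone--Weierstrass theorem can
be used; see \cite{BDP26}. The Euler nonlinearity is neither local nor
associative. We show that it has a Stone--Weierstrass theorem all the same. An
infinite dimensional algebra generated by analytic functions is dense exactly
when its velocity fields separate points and tangent vectors. The same
hypothesis gives exponential mixing for smooth profiles, and it is an open
condition. For trigonometric polynomials it fails only if the noise has a
symmetry or all its wave vectors have the same length. For instance, the noise
\[
 \big(\cos x_1+2\cos x_2+\sin(x_1+x_2)\big)\,dW_1(t),
\]
and every noise with a nearby smooth profile, makes \eqref{sns} exponentially
mixing for all $\nu>0$.

The idea is as follows. If $\phi$ is orthogonal to $V(g)$, then the quadratic
form defined by the strain of $\phi$ vanishes on $V(g)$. So do its products with
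linearized Euler operators, whose symbols are the velocity fields of $V(g)$.
Stone--Weierstrass approximation of \emph{symbols} then yields an elliptic form
vanishing on $V(g)$, unless the strain is flat at some point. An elliptic form
cannot vanish on an infinite dimensional space. Testing quadratic identities at
high frequency is the principle behind microlocal defect measures
\cite{Tar90,Ger91}, and our separation conditions are familiar from the
two-point and tangent motions of stochastic flows \cite{DKK04}. The passage from
brackets to mixing follows known lines.

After stating the results we develop the algebraic theory and derive mixing from
it. We then give some examples, and finally treat all noises with finitely many
modes.

\section{Definitions and Main Results}\label{sec:def}

Let $\T=\R^2/\Lambda$, where $\Lambda$ is any lattice, with area normalized to
one. The \textsc{frequencies} are the $k\in\R^2$ for which $e_k=e^{ik\cdot x}$
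is $\Lambda$-periodic. Let $H$ be the space of real square integrable functions
of mean zero, with norm $\|\cdot\|$. We write $H^s$ for the Sobolev spaces, with
$\|a\|_s=\|(-\Delta)^{s/2}a\|$, and $H^\infty$ for the smooth elements of $H$
with the $C^\infty$ topology. Put $\xi^\perp=(-\xi_2,\xi_1)$,
$\psi_a=\Delta^{-1}a$, $u_a=\nabla^\perp\psi_a$ and
$\{f,h\}=\nabla^\perp f\cdot\nabla h$.

\remark[Algebras] Let $B(a,b)=u_a\cdot\nabla b+u_b\cdot\nabla a$. In Fourier
variables
\begin{equation}\label{triad}
 B(e_k,e_l)=(k^\perp\cdot l)\big(|k|^{-2}-|l|^{-2}\big)\,e_{k+l}.
\end{equation}
A linear subspace $V\subset H^\infty$ is an \textsc{algebra} if
$B(V,V)\subset V$. The smallest algebra containing $g_1,\dots,g_m$ is $V(g)$.

\remark[Separation] A subspace $V\subset H^\infty$ is \textsc{separating} if
\begin{enumerate}
\item for all $x\ne y$ in $\T$, the map $v\mapsto(u_v(x),u_v(y))$ sends $V$ onto $\R^2\times\R^2$;
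\item for all $x\in\T$, the map $v\mapsto(u_v(x),\nabla u_v(x))$ sends $V$ onto
$\R^2\times\mathfrak{sl}_2(\R)$.
\end{enumerate}
An algebra is \textsc{ample} if it is separating and infinite dimensional.

\remark[Exponential Mixing] Let $\X\subset H$ be a closed subspace preserved by
\eqref{sns}. The equation is \textsc{exponentially mixing on $\X$} if it has
exactly one invariant probability measure $\mu$ on $\X$, and there are
$C,c,\eta>0$ such that
\[
 \Big|\E f(\omega(t))-\int f\,d\mu\Big|\le Ce^{-ct+\eta\|\omega(0)\|^2}
 \big(\sup|f|+\sup\|\nabla f\|\big)
\]
for all $\omega(0)\in\X$, $t\ge0$ and $f\in C^1_b(\X)$. In particular the
$\X$-valued stationary solution is then unique in law. The constants may depend
on $\nu$ and $g$.

\begin{theorem}\label{thm:mix}
If $V(g)$ is ample, then \eqref{sns} is exponentially mixing on $H$ for every $\nu>0$.
\end{theorem}

\begin{theorem}\label{thm:SW}
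Let $g_1,\dots,g_m$ be real analytic. Then $V(g)$ is dense in $H^\infty$ if and
only if it is ample.
\end{theorem}

\begin{theorem}\label{thm:open}
For every $m\ge1$, the set of $g$ for which $V(g)$ is ample is open and dense in
$(H^\infty)^m$.
\end{theorem}

\remark When ampleness holds, finitely many brackets certify it. Finitely many
of them separate (Lemma \ref{l:finite}). These determine a number $D$ such that
$\dim V(g)>D$ forces $\dim V(g)=\infty$ (Lemma \ref{l:gap}).

\remark[Symmetries] An isometry $T$ of $\R^2$ acts on vorticities by
$T^*a=(\det DT)\,a\circ T$. This action commutes with $\Delta$ and with $B$. The
\textsc{symmetry group} $\Gamma$ of the noise consists of the $T$ with
$T^*g_j=g_j$ for all $j$. It contains the translations by $\Lambda$. The space
$H_\Gamma$ of $\Gamma$-invariant elements of $H$ contains $V(g)$ and is
preserved by \eqref{sns}. It equals $H$ exactly when $\Gamma=\Lambda$.

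\begin{theorem}\label{thm:trig}
Let $g_1,\dots,g_m$ be trigonometric polynomials, and let $\mathcal K$ be the
set of frequencies which occur in them.
\begin{enumerate}
\item If $\mathcal K$ lies neither on a circle centered at $0$ nor on a line
through $0$, then \eqref{sns} is exponentially mixing on $H_\Gamma$ for every
$\nu>0$.
\item The following are equivalent: (a) $V(g)$ is dense in $H$; (b) $V(g)$ is
ample; (c) $\Gamma=\Lambda$ and $\mathcal K$ contains two vectors of different
lengths.
\end{enumerate}
\end{theorem}

In the two cases left out of part 1, the nonlinearity vanishes on the span of
the forced modes, and the solution started from rest is an Ornstein--Uhlenbeck
process. So for \emph{every} noise with finitely many modes, the law of the flow
started from rest converges exponentially fast. For independently forced sines
and cosines, Theorem \ref{thm:trig} is due to Hairer and Mattingly
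\cite{HM06,HM08}.

\remark We do not treat a deterministic body force. The classification by
symmetry is proved only for finitely many modes. When $\Gamma\ne\Lambda$ we say
nothing about invariant measures outside $H_\Gamma$. That degenerate noises can
really destroy uniqueness is shown in \cite{LLS26}, for $\mathcal K$ on a circle.

\section{Properties of Separating Algebras}\label{sec:alg}

We use the calculus of classical pseudodifferential operators on $\T$, including
changes of variables and G\aa rding's inequality \cite{Tay81}. Functions may be
complex, $V_\C$ is the complexification of $V$, and $\Delta^{-1}$ is zero on
constants. ``Symbol'' means principal symbol. An arbitrary operator has
\textsc{order} $n$ if it is bounded from $H^{s+n}$ to $H^s$ for all $s$. An
operator $M$ \textsc{vanishes on $V$} if $\ip{Ma}{b}=0$ for all $a,b\in V_\C$.

\subsection{Symbols}

The linearized Euler operator is $L_v=B(v,\cdot)=u_v\cdot\nabla+K_v$, where $K_v$
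is pseudodifferential of order $-1$. The symbol of $-iL_v$ is
\[
 \sigma_v(x,\xi)=u_v(x)\cdot\xi .
\]
Let $X_v=\partial_\xi\sigma_v\cdot\partial_x-\partial_x\sigma_v\cdot\partial_\xi$
be the lift of $u_v$ to the phase space $\T\times(\R^2\setminus0)$. Where the
second separation condition holds, the $X_v$ span the tangent space of phase
space.

The \textsc{strain} $S_\phi$ of a function $\phi$ is the symmetric part of
$\nabla\nabla^\perp\phi$. Its entries are $\pm\partial_1\partial_2\phi$ and
$\frac12(\partial_1^2-\partial_2^2)\phi$, so it vanishes identically on $\T$ only
for constant $\phi$. Since
$B(a,b)=\operatorname{curl}\operatorname{div}(u_a\otimes u_b+u_b\otimes u_a)$,
\begin{equation}\label{strain}
 \int\phi\,B(a,\bar b)\,dx=2\int S_\phi u_a\cdot\overline{u_b}\,dx=:2\ip{M_\phi a}{b}.
\end{equation}
For smooth $\phi$ the operator $M_\phi$ is pseudodifferential of order $-2$, with symbol
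\[
 s_\phi(x,\xi)=|\xi|^{-4}\,S_\phi(x)\xi^\perp\cdot\xi^\perp .
\]
If $V$ is an algebra and $\phi\perp V$, then $M_\phi$ vanishes on $V$.

\begin{lemma}\label{l:finite}
A separating space contains $v_1,\dots,v_r$ whose span is separating. This
property of $(v_1,\dots,v_r)$ is open in $(H^\infty)^r$.
\end{lemma}
\bpf By compactness of $\T$, finitely many $v_i$ satisfy the second condition,
and this is stable. If $y=x+te$ with $|e|=1$, then
$\big(u(x),t^{-1}(u(y)-u(x))\big)$ differs by $O(t)$ from
$\big(u(x),e\cdot\nabla u(x)\big)$. The latter map is onto, uniformly in $x$ and
$e$. So there is $\delta>0$ such that the first condition holds at distances
less than $\delta$, for these $v_i$ and all nearby ones. The remaining pairs
$(x,y)$ form a compact set. \epf

Fix such $v_1,\dots,v_r$. Each $L_v$ generates a strongly continuous group on
every $H^s$. By Duhamel's formula, $e^{tL_v}$ is composition with the time $t$
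flow of $u_v$, plus an operator of order $-1$. Let $\mathcal G$ be the group
generated by the $e^{tL_{v_i}}$. Up to order $-1$, each $\gamma\in\mathcal G$ is
composition with an area preserving diffeomorphism $Y$. Put
\[
 \kappa_\gamma(x,\xi)=\big(Y^{-1}x,\ DY(Y^{-1}x)^T\xi\big).
\]
If $M$ is pseudodifferential of order $n$ with symbol $s$, then
\begin{equation}\label{egorov}
 \gamma^*M\gamma=(\text{operator with symbol }s\circ\kappa_\gamma)+(\text{operator of order }n-1).
\end{equation}
The maps $\kappa_\gamma$ form the group generated by the flows of the $X_{v_i}$.
Its orbits are open and phase space is connected, so it acts transitively.

\subsection{Functions Orthogonal to an Ample Algebra}

The next lemma is the central step.

\begin{lemma}\label{l:garding}
Let $V$ be a separating algebra. Consider a family of operators vanishing on
$V$. Suppose that each is, up to order $-3$, a pseudodifferential operator of
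order $-2$ whose symbol is real and even in $\xi$. If these symbols have no
common zero in $\T\times(\R^2\setminus0)$, then $V$ is finite dimensional.
\end{lemma}
\bpf Let $\sigma=(\sigma_{v_1},\dots,\sigma_{v_r})$, with $v_i\in V$ from Lemma
\ref{l:finite}. The set $\Sigma=\{|\sigma|=1\}$ is compact and meets every ray
$\{(x,t\xi):t>0\}$, $\xi\neq0$. Choose finitely many operators $M_j$ of the family
whose symbols satisfy $\sum s_j^2>0$ on $\Sigma$.

By separation, $\sigma(x,\xi)=\pm\sigma(x',\xi')$ on $\Sigma$ only if $x=x'$ and
$\xi=\pm\xi'$. By the Stone--Weierstrass theorem, even polynomials in $\sigma$
are therefore dense among the continuous functions on $\Sigma$ which are even in
$\xi$. Approximating each $s_j$, we find real even polynomials $p_j$ with
\[
 \sum_js_j\,p_j(\sigma)>0\quad\text{on }\Sigma .
\]
After multiplying their terms by powers of $|\sigma|^2$, we may take the $p_j$
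homogeneous of a common degree $2n\ge4$.

Let $P_j=p_j(-iL_{v_1},\dots,-iL_{v_r})$, with the factors in any order. It maps
$V_\C$ into itself, so $M=\sum M_jP_j$ vanishes on $V$. Up to order $2n-3$, the
operator $M$ is pseudodifferential of order $2n-2$ with a positive symbol.
G\aa rding's inequality gives
\[
 0=\operatorname{Re}\ip{Ma}{a}\ge c\|a\|_{n-1}^2-C\|a\|_{n-3/2}^2,\qquad a\in V .
\]
The embedding $H^{n-1}\subset H^{n-3/2}$ is compact, so $\dim V<\infty$. \epf

We call a function \textsc{flat} at a point if it vanishes there with all its derivatives.

\begin{lemma}\label{l:flat}
If $V$ is ample, there is $x_0\in\T$ such that $S_\phi$ is flat at $x_0$ for
every $\phi\in H^\infty$ orthogonal to $V$.
\end{lemma}
\bpf Let $M$ be pseudodifferential of order $-2$, with symbol $s$, and vanish on
$V$. For $v\in V$ the operator $L_v^*M+ML_v$ also vanishes on $V$. It equals
$[M,u_v\cdot\nabla]+K_v^*M+MK_v$, so it is pseudodifferential of order $-2$ with
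symbol $-X_vs$. Lemma \ref{l:garding} therefore applies to the family of all
\[
 X_{w_1}\cdots X_{w_n}s_\phi,\qquad n\ge0,\quad w_i\in V,\quad\phi\perp V,
\]
and shows that they have a common zero $(x_0,\xi_0)$. Four of the fields $X_w$
form a frame near this point, so every $s_\phi$ is flat there. Differentiating
$|\xi|^4s_\phi$ twice in $\xi$ shows that $S_\phi$ is flat at $x_0$. \epf

\bpf[Proof of Theorem \ref{thm:SW}] A dense subspace is infinite dimensional. It
is also separating, because the maps in the definition are continuous on
$H^\infty$ and send it onto finite dimensional spaces. Suppose conversely that
$V=V(g)$ is ample, and let $\bar V$ be its closure in $H^\infty$.

We first show that $\mathcal G$ preserves $\bar V$. Put
$|a|_\rho=\sum_ke^{\rho|k|}|\hat a(k)|$, and choose $\rho>0$ with
$|g_j|_{2\rho}<\infty$ for all $j$. The coefficient in \eqref{triad} is
$O(|k|+|l|)$. Hence $|v|_{\rho'}<\infty$ for all $v\in V$ and $\rho'<2\rho$, and
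\[
 |L_va|_{\rho'-\delta}\le C_v\delta^{-1}|a|_{\rho'},\qquad 0<\delta<\rho'\le\rho .
\]
So $|L_v^na|_{\rho/2}\le(2C_vn/\rho)^n|a|_\rho$. The exponential series for
$e^{tL_v}a$, $a\in V$, thus converges in $H^\infty$ on a time interval which does
not depend on $a$. It follows that $e^{tL_v}\bar V\subset\bar V$ for small $|t|$,
and then for all $t$.

Let $\phi\in H^\infty$ be orthogonal to $V$. Then $M_\phi$ vanishes on $\bar V$,
so $\gamma^*M_\phi\gamma$ vanishes on $V$ for all $\gamma\in\mathcal G$. If
$\phi\ne0$, the symbols $s_\phi\circ\kappa_\gamma$ have no common zero, by
transitivity. This contradicts \eqref{egorov} and Lemma \ref{l:garding}. Hence
$\phi=0$.

Finally let $N$ be the annihilator of $V$ in some $H^{-s}$. It is closed and
invariant under the groups generated by $A_i=L_{v_i}^*$. So it is invariant under
the semigroups $e^{tA_i^2}$, which are Gaussian averages of these groups. On
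$H^{-s}$ each $A_i$ is skew up to a bounded operator. Therefore
$\operatorname{Re}\ip{A_i^2a}{a}_{-s}\le C\|a\|_{-s}^2$ and
$\|e^{tA_i^2}\|\le e^{Ct}$. The operator $A=\sum A_i^2$ has symbol $-|\sigma|^2$,
so it generates a smoothing semigroup and has $H^\infty$ as a core. By Trotter's
product formula $e^{tA}N\subset N$. For $t>0$ the elements of $e^{tA}N$ are
smooth, hence zero. Letting $t\to0$ gives $N=0$, and the Hahn--Banach theorem
finishes the proof. \epf

\subsection{Stability}

Being infinite dimensional is not usually an open property. For separating
algebras it is, because there is a gap in the possible dimensions.

\begin{lemma}\label{l:gap}
Let the span of $v_1,\dots,v_r$ be separating. There are $D<\infty$ and a
neighborhood of $(v_1,\dots,v_r)$ in $(H^\infty)^r$ such that every finite
dimensional algebra containing an $r$-tuple from this neighborhood has dimension
at most $D$.
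\end{lemma}
\bpf Let $G_\gamma(x,\xi)$ be the length of the second component of
$\kappa_\gamma(x,\xi)$. By transitivity, homogeneity and compactness, there are
$\gamma_1,\dots,\gamma_n\in\mathcal G$ with $\max_jG_{\gamma_j}>2|\xi|$ on all of
phase space. Take $C_0>\sum_j\|\gamma_j\|^2_{H\to H}$ and then an integer $s$ with
$4^s\ge C_0+2$. The symbol $\sum_jG_{\gamma_j}^{2s}-4^s|\xi|^{2s}$ is positive. By
\eqref{egorov}, G\aa rding's inequality and interpolation,
\begin{equation}\label{stretch}
 \sum_j\|\gamma_ja\|_s^2\ge4^s\|a\|_s^2-C\|a\|_{s-1/2}^2\ge(C_0+1)\|a\|_s^2-C_1\|a\|^2 .
\end{equation}
Now perturb the $v_i$, keeping the words which define the $\gamma_j$. The strict
bounds involving $2|\xi|$ and $C_0$ can be arranged to hold on a neighborhood,
which fixes $s$. The constant $C_1$ then depends on finitely many derivatives of
the $v_i$, so it is uniform on a smaller neighborhood.

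Let $V$ be a finite dimensional algebra containing the perturbed $v_i$. It is
invariant under the $L_{v_i}$, hence under the $\gamma_j$. Let $\Theta$ be the
maximum of $\|a\|_s^2$ over $a\in V$ with $\|a\|=1$. At a maximizer,
\eqref{stretch} gives
\[
 C_0\Theta\ge\Theta\sum_j\|\gamma_ja\|^2\ge\sum_j\|\gamma_ja\|_s^2\ge(C_0+1)\Theta-C_1 .
\]
So $\Theta\le C_1$, and $\dim V$ is at most the number of frequencies with
$|k|^{2s}\le C_1$. \epf

\bpf[Proof of openness in Theorem \ref{thm:open}] Let $V(g)$ be ample. Choose
$v_1,\dots,v_r$ by Lemma \ref{l:finite}, then $D$ by Lemma \ref{l:gap}, and then
$D+1$ linearly independent elements of $V(g)$. These finitely many elements are
linear combinations of iterated brackets, so they depend continuously on $g$. For
$g'$ near $g$ the algebra $V(g')$ is thus separating and has dimension greater
than $D$. By Lemma \ref{l:gap} it is ample. \epf

Density is proved in Section \ref{sec:ex}.

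\section{Uniqueness of Stationary Solutions}\label{sec:uniq}

In this section $\X$ is the subspace of $H$ fixed by some finite group of
isometries of $\T$, possibly trivial, which fixes every $g_j$. Theorem
\ref{thm:mix} follows at once from Lemma \ref{l:flat} and the next statement.

\begin{lemma}\label{l:mix}
Suppose that for every countable family of functions $\phi\in\X\cap H^\infty$
orthogonal to $V(g)$, there is a point at which all the $S_\phi$ are flat. Then
\eqref{sns} is exponentially mixing on $\X$ for every $\nu>0$.
\end{lemma}

We use standard facts about \eqref{sns}, valid for all smooth $g_j$; see
\cite{HM06} and \cite[Chapter 2]{KS12}. The map $(\omega_0,W)\mapsto\omega(1)$ is
$C^1$ from $H\times C([0,1];\R^m)$ to $H$. On bounded sets its derivative is
bounded and its values are bounded in $H^1$. Let $J_{t,1}$ be the linearized flow
from time $t$ to time $1$. The derivative in $\omega_0$ is the compact operator
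$J=J_{0,1}$. The derivative in $W$ in the direction $\int_0^\cdot h$, with
$h\in L^2([0,1];\R^m)$, is
\[
 \A h=\int_0^1J_{t,1}\sum_jg_jh_j(t)\,dt .
\]
For small $\eta$, for $t\le1$ and for every $\eps>0$,
\begin{gather*}
 \E e^{\eta\|\omega(t)\|^2}\le Ce^{\eta e^{-ct}\|\omega_0\|^2},\qquad
 \E e^{\eta\nu\int_0^1\|\omega\|_1^2dt}\le Ce^{\eta\|\omega_0\|^2},\\
 \|J\|\le C_\eps e^{\eps\int_0^1\|\omega\|_1^2dt}.
\end{gather*}
Fix a small $\eta$ and take the Lyapunov function $U(\omega)=e^{\eta\|\omega\|^2}$.
Let $P_t$ be the transition semigroup. By the Cauchy--Schwarz and Jensen
inequalities there is $\vartheta<1$ with
\begin{equation}\label{lyap}
 \E\big[(1+\|J\|^2)U(\omega(1))^2\big]\le CU(\omega_0)^{2\vartheta},\qquad
 P_nU\le CU^{\vartheta^n},\qquad P_tU\le CU
\end{equation}
for all integers $n\ge0$ and all $t\ge0$.

The hypothesis of Lemma \ref{l:mix} is used only through the following lemma. The
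first half of its proof is a pathwise form of the bracket argument of
\cite{MP06,BM07}.

\begin{lemma}\label{l:range}
Under the hypothesis of Lemma \ref{l:mix} there is a set $\Omega_0$ of full Wiener
measure such that $\A$ has dense range in $\X$ for all $W\in\Omega_0$ and
$\omega_0\in\X$.
\end{lemma}
\bpf Let $\Omega_0$ consist of the $\frac13$-H\"older paths such that, for each
rational $s\in(0,1)$, every point of $\R^m$ is a limit point of
$(W(t)-W(s))/\sqrt{t-s}$ as $t\downarrow s$. It has full measure by scaling and
Blumenthal's law. Let $\phi_1\in\X$ be orthogonal to the range of $\A$, and put
$\phi(t)=J_{t,1}^*\phi_1\in\X$. Then $\ip{\phi(t)}{g_j}=0$ on $I=(0,1)$, and
\begin{equation}\label{adjoint}
 -\partial_t\phi=\nu\Delta\phi+\{\psi_\omega,\phi\}-\Delta^{-1}\{\omega,\phi\}.
\end{equation}
By parabolic regularity, $\phi$ and $z=\omega-\sum g_jW_j$ belong to $C^1(I;H^\infty)$.

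Let $F(\omega)=\nu\Delta\omega-\frac12B(\omega,\omega)$. Let $\mathcal N$ be the
space of continuous polynomial vector fields $Y$ on $H^\infty$ such that
$\ip{\phi(t)}{Y(\omega(t))}=0$ on $I$. For $Y\in\mathcal N$ and rational $s$, Taylor's
formula gives
\[
 \sum_j\ip{\phi(s)}{DY(\omega(s))g_j}\,\big(W_j(t)-W_j(s)\big)=O(|t-s|^{2/3}).
\]
By the choice of $\Omega_0$ all the coefficients vanish. By continuity,
$[g_j,Y]=DY\,g_j\in\mathcal N$. Iterating this, and using that $Y$ is a
polynomial, we get $\ip{\phi(t)}{Y(z(t)+b)}=0$ for all $t\in I$ and all $b$ in the
span of the $g_j$. Differentiate in $t$ and then put $b=\sum g_jW_j(t)$. This
shows that $[F,Y]\in\mathcal N$.

By the Jacobi identity, the polynomial fields $Z$ with
$[Z,\mathcal N]\subset\mathcal N$ form a Lie algebra $\mathcal L$. We have shown
that it contains $F$ and the $g_j$. If the constant fields $a$ and $b$ lie in
$\mathcal L\cap\mathcal N$, so does $[a,[b,F]]=-B(a,b)$. Hence
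$V(g)\subset\mathcal N$, that is, $\phi(t)\perp V(g)$ for all $t\in I$.

Apply the hypothesis to the $\phi(t)$ with $t$ rational. By continuity there is a
point at which $S_{\phi(t)}$ is flat for every $t\in I$. Lemma \ref{l:ucp} in the
appendix gives $\phi=0$ on $I$. Letting $t\to1$ gives $\phi_1=0$. \epf

We now derive a gradient bound of the kind introduced in \cite{HM06,HM08}. As in
\cite{KNS20}, density of the range is enough, with no quantitative estimate.

\bpf[Proof of Lemma \ref{l:mix}] Let $\mathcal B$ be the Banach space of complex
$C^1$ functions on $\X$ for which
\[
 |f|_0=\sup|f|/U\quad\text{and}\quad|f|_1=\sup\|\nabla f\|/U
\]
are finite. By \eqref{lyap}, $P_1$ is bounded on $\mathcal B$ and
$\nabla P_1f=\E J^*\nabla f(\omega(1))$. Moreover, for each $\eps>0$ there is a
compact $K\subset\X$ with
\begin{equation}\label{tight}
 \E\big[(1+\|J\|)\,U(\omega(1))\,\ONE\{\omega(1)\notin K\}\big]\le\eps U(\omega_0),
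 \qquad\omega_0\in\X .
\end{equation}
Indeed the left side is at most $CU(\omega_0)^\vartheta\,\PP\{\omega(1)\notin K\}^{1/2}$.
For large $\omega_0$ use $\vartheta<1$. On a ball, use tightness of $\omega(1)$.

We claim that for each compact $K$ and each $\eps>0$ there is $C$ with
\begin{equation}\label{local}
 \|\nabla P_1f(\omega_0)\|\le\eps|f|_1+C|f|_0,\qquad\omega_0\in K .
\end{equation}
It suffices to prove this near a given point $\bar\omega$. Let $\delta>0$ and
$W\in\Omega_0$. Since $J$ is compact and $\A$ has dense range, there is a finite
rank operator $R:\X\to L^2([0,1];\R^m)$ with $\|J-\A R\|<\delta$ on $\X$ at
$(\bar\omega,W)$. The inequality persists near $(\bar\omega,W)$.

Take a compact $\Omega_1\subset\Omega_0$ of probability at least $1-\delta^2$.
Cover it by finitely many open balls in path space, on each of which one operator
$R_i$ works for all $\omega_0$ near $\bar\omega$. Take Lipschitz functions
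$\chi_i\ge0$ supported in these balls, with $\sum\chi_i\le1$ and with equality on
$\Omega_1$. For a unit vector $\xi\in\X$ put $h_i=R_i\xi$. Then
\[
 \Big\|J\xi-\sum_i\chi_i\A h_i\Big\|\le\delta+\|J\|\,\ONE\{W\notin\Omega_1\}.
\]
The Cameron--Martin integration by parts formula gives
\[
 \E\big[\chi_i\,\nabla f(\omega(1))\cdot\A h_i\big]
 =\E\Big[f(\omega(1))\Big(\chi_i\int_0^1h_i\cdot dW-D_i\chi_i\Big)\Big],
\]
where $D_i$ is the derivative in the direction $\int_0^\cdot h_i$. The right side is
at most $C|f|_0$ in modulus, uniformly in $\xi$. By \eqref{lyap} the remaining part
of $\nabla P_1f\cdot\xi$ is at most $C'\delta|f|_1$, with $C'$ independent of
$\delta$. This proves \eqref{local}.

Apply \eqref{tight} and \eqref{local} to
$\nabla P_2f=\E J^*\nabla P_1f(\omega(1))$. We get
$|P_2f|_1\le\frac12|f|_1+C|f|_0$, and by iteration
\begin{equation}\label{DF}
 \|P_{2n}f\|_{\mathcal B}\le2^{-n}\|f\|_{\mathcal B}+C|f|_0 .
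\end{equation}
By \eqref{tight} and the Arzel\`a--Ascoli theorem, $P_2$ maps the unit ball of
$\mathcal B$ to a set which is totally bounded for $|\cdot|_0$. Hennion's theorem
\cite{Hen93} states that this property and \eqref{DF} bound the essential spectral
radius of $P_2$ on $\mathcal B$ by $\frac12$. By \eqref{DF} the powers of $P_2$ are
also bounded.

It remains to find the eigenvalues of modulus one. Let $P_2f=\lambda f$ with
$|\lambda|=1$. Then $|f|\le|f|_0P_{2n}U$ for all $n$, so $f$ is bounded by
\eqref{lyap}. Hence $\lambda^{-n}f(\omega(2n))$ is a bounded martingale, and it
converges almost surely.

By \eqref{lyap} and Fatou's lemma, $\liminf\|\omega(2n)\|<\infty$ almost surely.
Given $R$ and $\eps$, the energy estimate for $\omega-\sum g_jW_j$ yields $n$ and
$\delta$ with the following property: if $\|\omega_0\|\le R$ and $|W|\le\delta$ on
$[0,2n+2]$, then $\|\omega(2n)\|$ and $\|\omega(2n+2)\|$ are less than $\eps$. This
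condition on $W$ has positive probability. By the Markov property there is, almost
surely, a sequence $n_j\to\infty$ along which both $\omega(2n_j)$ and
$\omega(2n_j+2)$ tend to $0$.

The increments of the martingale tend to zero, so $(\lambda-1)f(0)=0$. If
$\lambda\ne1$, its limit is $0$ and so $f=0$. If $\lambda=1$, its limit is $f(0)$ and
so $f$ is constant. There is no Jordan block at $1$, since the powers are bounded.
Therefore $P_{2n}$ converges exponentially fast, in operator norm, to a projection
onto the constants. The last bound in \eqref{lyap} extends the convergence in
$|\cdot|_0$ to all times. An invariant measure exists by the Krylov--Bogoliubov
argument. For $f\in C_b^1(\X)$ the limiting constant is the integral of $f$ against
any invariant measure, so that measure is unique. \epf

\section{Basic Examples}\label{sec:ex}

The examples below use Theorem \ref{thm:trig}, which is proved in the next section.

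\subsection{One Brownian Motion}

Let $g_1$ be a trigonometric polynomial whose frequencies include a basis $k,l$ of
the frequency lattice, the vector $k+l$, and two vectors of different lengths.
Suppose that
\begin{enumerate}
\item if $p,q$ are frequencies of $g_1$ with $|p|=|q|$ and
$|\hat g_1(p)|=|\hat g_1(q)|$, then $p=\pm q$;
\item the number $\hat g_1(k)\hat g_1(l)\overline{\hat g_1(k+l)}$ is not real.
\end{enumerate}
By the first condition, the linear part of a symmetry sends each of $k,l,k+l$ to
itself or its negative. So it is $\pm I$. A translation fixing $g_1$ belongs to
$\Lambda$. If $x\mapsto b-x$ fixed $g_1$, then all the numbers
$\hat g_1(p)e^{ip\cdot b/2}$ would be real, against the second condition. Thus
$\Gamma=\Lambda$ and $V(g_1)$ is ample. On the standard torus this covers
$\cos x_1+2\cos x_2+\sin(x_1+x_2)$.

\bpf[Completion of Proof of Theorem \ref{thm:open}] Truncate the Fourier series of
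an arbitrary $g_1\in H^\infty$ at a high frequency. A small change of the
coefficients achieves all the conditions above. Then $V(g)\supset V(g_1)$ is ample,
whatever the other profiles are. \epf

\subsection{Four Deformed Modes}

On the standard torus the profiles $\cos x_1$, $\sin x_1$, $\cos(x_1+x_2)$,
$\sin(x_1+x_2)$ of \cite{HM06} have $\Gamma=\Lambda$. So there are $n$ and $\eps>0$
such that any four profiles in $H^\infty$ within distance $\eps$ of these in $C^n$
make \eqref{sns} exponentially mixing. Neither $n$ nor $\eps$ depends on $\nu$.

\section{Application to Noise with Finitely Many Modes}\label{sec:trig}

Throughout this section the $g_j$ are trigonometric polynomials, $V=V(g)$, and
$\mathcal K$ lies neither on a circle centered at $0$ nor on a line through $0$. The
translations in $\Gamma$ then form a lattice, and replacing $\Lambda$ by it does not
change $H_\Gamma$. The linear parts of elements of $\Gamma$ permute the finite
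spanning set $\mathcal K$. So we may regard $\Gamma$ as a finite group of isometries
of $\T$.

We show in turn that $V$ fills a positive proportion of Fourier space, that its
symbols separate almost all $\Gamma$-orbits, and that these two facts can replace
Lemma \ref{l:garding}.

\subsection{Growth of the Algebra}

Let $V_N$ be the space of elements of $V_\C$ whose frequencies satisfy $|k|\le N$.

\begin{lemma}\label{l:growth}
There is $c>0$ such that $\dim V_N\ge cN^2$ for all large $N$.
\end{lemma}
\bpf Say that $k$ and $l$ \emph{interact} if they are not parallel and $|k|\ne|l|$.
This means that the coefficient in \eqref{triad} is nonzero. Order the frequencies by
a linear form $\ell$ which is injective on them. The \emph{lead} of a trigonometric
polynomial is its highest frequency. Let $\mathcal S_\ell$ be the set of leads of
nonzero elements of $V_\C$. If the leads of $a$ and $b$ interact, their sum is the
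lead of $B(a,b)$.

Suppose that for some $\ell$ there are $a,b\in V_\C$ with interacting leads $p,q$.
Every $ip+jq$ with $i,j\ge1$ interacts with $p$ or with $q$. So $\mathcal S_\ell$
contains such a vector $k_0$ with $i+j$ as large as we like. Choose it so that all
the vectors $k_0+ip+jq$, $i,j\ge0$, are longer than $p$ and $q$. If $f\in V_\C$ has
lead $k_0$, then $L_a^iL_b^jf$ has lead $k_0+ip+jq$ and lies in $V_{C(1+i+j)}$.
Elements with distinct leads are independent, so the lemma follows. We now assume
that no $\mathcal S_\ell$ contains an interacting pair, and reach a contradiction in
two steps.

\emph{Step 1: $V$ is finite dimensional.} It is enough to show that all elements of
$\mathcal S_\ell$ have the same length. If they do not, they all lie on one line $E$
through $0$. Some $a\in V_\C$ has a frequency off $E$. Let $k$ be its lead and $k+d$
its highest frequency off $E$. Choose $b\in V_\C$ with lead $l$, $|l|\ne|k|$. Let
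$l+d'$ be its highest frequency off $E$, with $d'=-\infty$ if there is none.

Two frequencies on $E$ do not interact. So the highest frequency that can occur in
$B(a,a)$ is $2k+d$, and it arises only from the pair $k,\,k+d$. It is off $E$, so
it cannot be a lead. Hence $|k+d|=|k|$. Likewise $|l+d'|=|l|$ if $d'\ne-\infty$. If
$d=d'$, these identities give $k\cdot d=l\cdot d\ne0$, so $k=l$, which is false. If
$d>d'$, the highest frequency that can occur in $B(a,b)$ is $k+l+d$, and it arises
only from the pair $k+d,\,l$. This pair interacts, so we have a lead off $E$. The
case $d'>d$ is symmetric. This proves Step 1.

\emph{Step 2: the frequencies of $V$ lie on a circle.} This is a theorem of Elgindi,
Hu and \v Sver\'ak \cite{EHS17}; we include a proof for an arbitrary lattice. By Step
1 there is a real $a\in V$ in which every frequency of $V$ occurs. The convex hull
$\mathcal P$ of these frequencies is a polygon with $0$ in its interior, and
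$B(a,a)$ has no frequency outside $\mathcal P$.

List in order the frequencies $k_1,\dots,k_n$ of $a$ on an edge of $\mathcal P$. The
sum $k_1+k_2$ lies outside $\mathcal P$ and arises from no other pair. So
$|k_1|=|k_2|$, and likewise $|k_{n-1}|=|k_n|$. The midpoints of both pairs are then
the point of the edge nearest to $0$, which forces $n=2$. Thus all vertices have the
same length, and the other frequencies are interior to $\mathcal P$ and shorter.
Write $a=a_1+a_2$ accordingly, so that $B(a,a)=2B(a_1,a_2)+B(a_2,a_2)$.

Suppose $a_2\ne0$. For any $\ell$, let $k$ and $q$ be the leads of $a_1$ and $a_2$.
Since $a_2$ is real, $0<\ell(q)<\ell(k)$. So $k+q$ lies outside $\mathcal P$ and
arises from no other pair. Hence $q=tk$ with $0<t<1$. Now let $\ell$ approach the
outer normal of an edge $[k,k']$ from either side. We find that the frequencies of
$a_2$ which are extreme in this normal direction span a segment $[tk,tk']$. Let $q$
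be the one next to $tk$. Then $k+q$ lies outside $\mathcal P$. It could arise
otherwise only from the pair $k',\,q-(k'-k)$, and the segment is too short to contain
$q-(k'-k)$. Since $k$ and $q$ interact, we have a contradiction. So $a_2=0$, against
the assumption on $\mathcal K$. \epf

A space of this size satisfies no linear differential equation.

\begin{lemma}\label{l:jets}
For each $n\ge1$, the set $O_n$ of points $x$ at which the map
$V\ni v\mapsto(\partial^\alpha\psi_v(x))_{1\le|\alpha|\le n}$ is onto is open and dense.
\end{lemma}
\bpf By analyticity it suffices to show that $O_n\ne\emptyset$. Suppose not. Near a
point of maximal rank, Cramer's rule gives a nonzero differential operator with
analytic coefficients which kills every $\psi_v$. Let $n'$ be its order. Choose a
point of this neighborhood and a closed geodesic of $\T$ through it which is
non-characteristic there. For $v\in V_N$, the vanishing on this geodesic of the
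normal derivatives of $\psi_v$ of orders $0,\dots,n'-1$ amounts to $O(N)$ linear
conditions. By the uniqueness part of the Cauchy--Kovalevskaya theorem they imply
$v=0$. So $\dim V_N=O(N)$, against Lemma \ref{l:growth}. \epf

\subsection{Symbols Detect Symmetries}

The group $\Gamma$ acts on $\T\times\R^2$ by $(x,\xi)\mapsto(Tx,DT\,\xi)$. Every
$\sigma_v$ with $v\in V$ is invariant, and so is $s_\phi$ when $\phi$ is
$\Gamma$-invariant.

\begin{lemma}\label{l:rigid}
There are $v_1,\dots,v_r\in V$ and a $\Gamma$-invariant Borel null set
$Z\subset\T\times\R^2$ with the following property. Put
$\sigma=(\sigma_{v_1},\dots,\sigma_{v_r})$. If $z\notin Z$ and
$\sigma(z')=\sigma(z)$, then $z'\in\Gamma z$.
\end{lemma}
\bpf View $\T$ as a product of two circles, so that the $\sigma_v$ are polynomials
on a real algebraic variety. By Hilbert's basis theorem, finitely many of the
equations $\sigma_v(z)=\sigma_v(z')$ imply all the others. This defines the $v_i$.
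Let $Z$ be the set of $z$ for which there is a solution $z'\notin\Gamma z$. It is
semialgebraic. Suppose it is not null. Then it has interior, and there is a
semialgebraic choice of $z'$ which is analytic on some ball \cite{BCR98}. We obtain
an analytic map $(x,\xi)\mapsto(T,\Xi)\notin\Gamma(x,\xi)$, lifted to
$\R^2\times\R^2$, such that
\begin{equation}\label{partner}
 u_v(x)\cdot\xi=u_v\big(T(x,\xi)\big)\cdot\Xi(x,\xi),\qquad v\in V .
\end{equation}
We shrink the ball whenever convenient.

\emph{Step 1: $T$ depends only on $x$ and preserves stream functions up to a factor.}
We may assume $x\in O_2$ and $\xi\ne0$. There the differentials $d\sigma_v$ have no
common kernel. By \eqref{partner}, $(T,\Xi)$ is a local diffeomorphism. So we may
also assume $T\in O_3$ and $\Xi\ne0$. Differentiate \eqref{partner} twice along a
fixed direction in $\xi$, and let $w$ be the first derivative of $T$ in this
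direction. We get a linear relation among the derivatives of $\psi_v$ at $T$. Its
third order part is $(w\cdot\nabla)^2\,\Xi\cdot\nabla^\perp\psi_v$. As $T\in O_3$,
this forces $w=0$. Hence $T=T(x)$, and $T$ is a local diffeomorphism of the plane.

Since the vectors $u_v(T)$ span $\R^2$, \eqref{partner} now shows that $\Xi$ is linear
in $\xi$. So $\nabla\psi_v=A(x)\nabla(\psi_v\circ T)$, with a matrix $A$ independent
of $v$. The curl of the right side vanishes, while the first and second derivatives of
$\psi_v\circ T$ at a point are arbitrary. The second order terms give $A=cI$, and
the first order terms give $\nabla c=0$. Thus, with a constant $c\neq0$,
\begin{equation}\label{similar}
 \psi_v=c\,\psi_v\circ T+\text{const},\qquad v\in V .
\end{equation}

\emph{Step 2: $T$ belongs to $\Gamma$.} Define $\tilde\Delta$ by
$\tilde\Delta(f\circ T)=(\Delta f)\circ T$, and put $\lambda=1/(c\det DT)$. For
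$a,b\in V$ write the definition of $B(a,b)$ at $x$ and at $T(x)$. By \eqref{similar},
\begin{equation}\label{two}
\begin{split}
 \Delta\psi_{B(a,b)}&=\{\psi_a,\Delta\psi_b\}+\{\psi_b,\Delta\psi_a\},\\
 \tilde\Delta\psi_{B(a,b)}&=\lambda\big(\{\psi_a,\tilde\Delta\psi_b\}+\{\psi_b,\tilde\Delta\psi_a\}\big).
\end{split}
\end{equation}
We eliminate $\psi_{B(a,b)}$. There are differential operators $P,\tilde P$ of order at
most $4$, with analytic coefficients and not both zero, such that
$P\Delta=\tilde P\tilde\Delta$. Indeed this is a homogeneous system of $28$ linear
equations in $30$ unknowns over the field of quotients of analytic functions on a disc.
Both operators are then nonzero and have the same order $n$. Replace $\partial$ by
$\xi$ in the top order parts of $P,\tilde P,\tilde\Delta$, and call the results
$p,\tilde p,G$. Then $p|\xi|^2=\tilde pG$.

Fix $a\neq0$. Put $D=u_a\cdot\nabla$, $R=\{\cdot,\Delta\psi_a\}$ and
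$\tilde R=\{\cdot,\tilde\Delta\psi_a\}$. By \eqref{two}, the differential operator
\[
 P(D\Delta+R)-\tilde P\lambda(D\tilde\Delta+\tilde R)
\]
kills every $\psi_b$. It also kills constants, so it is zero by Lemma \ref{l:jets}. Its
terms of order $n+3$ give $\lambda=1$. Subtracting $(P\Delta-\tilde P\tilde\Delta)D=0$,
we obtain
\[
 P\big([D,\Delta]+R\big)=\tilde P\big([D,\tilde\Delta]+\tilde R\big).
\]
The terms of order $n+2$ give $p\,X_a|\xi|^2=\tilde p\,X_aG$. Since $p\ne0$ on a dense
set, $X_a(G/|\xi|^2)=0$. The $X_a$ span the tangent space over $O_2$, so $G/|\xi|^2$ is
constant.

Hence $T$ multiplies lengths by a constant, and is the restriction of a similarity of
$\R^2$. By analyticity \eqref{similar} holds on the whole plane. Comparing the longest
frequencies on its two sides shows that $T$ is an isometry. Then $\lambda=1$ gives
$c=\det DT$, and so $T\in\Gamma$. Finally \eqref{partner} gives $\Xi=DT\,\xi$. This
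contradicts the choice of $(T,\Xi)$. \epf

\subsection{Vanishing of the Strain}

\begin{lemma}\label{l:szego}
Let $\Phi$ be a countable family of real $\Gamma$-invariant distributions which
annihilate $V$ and are smooth outside a finite set $F\subset\T$. Suppose that $F$ is
empty or that $\Gamma$ acts trivially on $\T$. Then there is a subset of
$\T\setminus F$ of positive area on which $S_\phi=0$ for all $\phi\in\Phi$.
\end{lemma}
\bpf Suppose first that $F$ is empty. Let $\Pi_N$ be the orthogonal projection onto
$V_N$, and put $\rho_N(x,k)=e_k(x)\overline{(\Pi_Ne_k)(x)}$. It has norm at most one in
$L^2(\T)$ and vanishes for $|k|>N$. Regard it as a step function of $\xi=k/N$, and
normalize $d\xi$ so that a cell of the frequency lattice has area one. Along a
subsequence, $\rho_N$ converges weakly in $L^2(\T\times\R^2)$ to a function $\rho$
supported in $\{|\xi|\le1\}$. By Lemma \ref{l:growth},
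\begin{equation}\label{mass}
 \int\rho=\lim N^{-2}\dim V_N\ge c .
\end{equation}
Let $A$ be pseudodifferential of order $n\ge1$ with symbol $f$. Then
$\|Ae_k-f(\cdot,k)e_k\|\le C|k|^{n-1}$, and therefore
\[
 N^{-2-n}\operatorname{tr}(\Pi_NA\Pi_N)=N^{-2-n}\sum_{0<|k|\le N}\ip{Ae_k}{\Pi_Ne_k}
 \longrightarrow\int f\rho .
\]
Take $A=M_\phi\,p(-iL_{v_1},\dots,-iL_{v_r})$, with the $v_i$ of Lemma \ref{l:rigid} and
$p$ homogeneous of degree at least $4$. This operator vanishes on $V$, so the traces are
zero. Put $w_\phi=s_\phi|\sigma|^4$, which is bounded on the support of $\rho$. We get
$\int w_\phi\,p(\sigma)\rho=0$ for every polynomial $p$, and hence for every bounded
Borel function $p$. By Lemma \ref{l:rigid}, each $\Gamma$-invariant Borel function agrees
outside $Z$ with a Borel function of $\sigma$. Thus
\[
 \int w_\phi f\rho=0\quad\text{for all bounded $\Gamma$-invariant Borel functions $f$.}
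\]
Let $Y$ be the common zero set of the $w_\phi$. Its complement is a countable disjoint
union of invariant Borel sets $E$, on each of which some $|w_\phi|$ is bounded below.
Taking $f=\ONE_E/w_\phi$ gives $\int_E\rho=0$. By \eqref{mass}, $\int_Y\rho\ge c$, so $Y$
has positive measure. Now $\sigma\ne0$ almost everywhere, and a quadratic form vanishing
on a set of positive measure is zero. Fubini's theorem gives the claim.

Suppose now that $F\ne\emptyset$. Cover $F$ by disjoint squares of side $\delta$ centered
at its points. Take cutoffs $\chi,\chi_1$ supported inside these squares, with $\chi=1$
near $F$ and $\chi_1=1$ near the support of $\chi$. For $a\in V_N$ with $\|a\|=1$, expand
$\chi_1\psi_a$ in the Fourier series of each square. The coefficients with frequency
$|\zeta|>2N$ are $O(|\zeta|^{-j})$ for every $j$, uniformly in $a$ and $N$. For large $N$
there are at most $C\delta^2N^2$ other coefficients. Let $V_N'\subset V_N$ be the subspace
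on which they vanish. If $\delta$ is small, then $\dim V_N'\ge cN^2/2$.

For unit vectors $a\in V_N'$, each derivative of $\psi_a$ is $O(N^{-j})$ near the support
of $\chi$, for every $j$. Let $P$ be a fixed polynomial in the $L_{v_i}$. Each derivative
of $u_{Pa}$ grows at most polynomially in $N$. By \eqref{strain}, the pairing of $\chi\phi$
with $B(Pa,\bar a)$ is therefore $O(N^{-j})$. As $\phi$ annihilates $V$, so is
$\ip{M_{(1-\chi)\phi}Pa}{a}$. The first part of the proof now applies to $V_N'$ and the
smooth functions $(1-\chi)\phi$, and gives $\int_Y\rho\ge c/2$. The $L^2$ norm of $\rho$ is
bounded independently of $\delta$, so the part of $Y$ above the squares contributes
$O(\delta)$. For small $\delta$ the rest of $Y$ has positive measure, and there
$(1-\chi)\phi=\phi$. \epf

\bpf[Proof of Theorem \ref{thm:trig}] A smooth function which vanishes on a measurable set
is flat at every density point of that set. So Lemma \ref{l:szego} with $F=\emptyset$ gives
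the hypothesis of Lemma \ref{l:mix} for $\X=H_\Gamma$. This proves part 1.

In part 2, (b) implies (a) by Theorem \ref{thm:SW}. Also (a) implies (c), because
$V\subset H_\Gamma$, and because $V$ is just the span of the $g_j$ when $\mathcal K$ lies on
a circle centered at $0$. Assume (c). Collinear frequencies would give a continuous group
of symmetries, so the assumptions of this section hold. By Lemma \ref{l:growth}, $V$ is
infinite dimensional. We must show that it is separating.

Let $d$ be a real distribution with finite support $F$ which annihilates the constants and
every $\psi_v$. We claim that
\begin{equation}\label{lap}
 d=\Delta d'\quad\text{for a distribution $d'$ supported in $F$.}
\end{equation}
Indeed $\phi=\Delta^{-1}d$ annihilates $V$ and is harmonic on the connected set
$\T\setminus F$. By Lemma \ref{l:szego} and analyticity, $S_\phi=0$ there. So the whole
Hessian of $\phi$ vanishes off $F$. By periodicity $\phi$ is constant off $F$, which proves
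\eqref{lap}.

A failure of the first separation condition gives a nonzero $d$ of order one, contrary to
\eqref{lap}. A failure of the second at $x$ gives a nonzero $d$ of order at most two
supported at $x$. By \eqref{lap} it is a multiple of $\Delta\delta_x$, so every $v\in V$
vanishes at $x$. Let $n\ge1$ be the least order of vanishing at $x$ among the elements of
$V$. Choose $a\in V$ and $|\alpha|=n-1$ with $w=\nabla\partial^\alpha a(x)\ne0$. For every
$b\in V$,
\[
 0=\partial^\alpha B(a,b)(x)=w\cdot\nabla^\perp\psi_b(x)+u_a(x)\cdot\nabla\partial^\alpha\Delta\psi_b(x).
\]
This relation has a nonzero first order part, which again contradicts \eqref{lap}. Hence
$V$ is ample. \epf

\appendix

\section{Unique Continuation for the Adjoint Equation}

The following lemma is a variant of the strong unique continuation theorem of Lin and Wang
\cite{LW22} for the time dependent Stokes system. We give a direct proof. The singular
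weight and the time cutoff follow the method of Vessella \cite{Ves03}; see also \cite{BGM20}.

\begin{lemma}\label{l:ucp}
Let $I$ be an open interval and $\omega\in C(I;H^\infty)$, and let
$\phi\in C^1(I;H^\infty)$ solve \eqref{adjoint}. If $S_{\phi(t)}$ is flat at $x_0$ for all
$t\in I$, then $\phi=0$.
\end{lemma}
\bpf Put $\theta=\Delta\phi$ and $q=(\partial_1-i\partial_2)^2\phi$. The real and imaginary
parts of $q$ are multiples of the entries of $S_\phi$. Applying $\Delta$ to \eqref{adjoint}
gives
\[
 -\partial_t\theta=\nu\Delta\theta+u_\omega\cdot\nabla\theta
 +2\sum_j\{\partial_j\psi_\omega,\partial_j\phi\},\qquad
 (\partial_1+i\partial_2)q=(\partial_1-i\partial_2)\theta .
\]
The sum over $j$ depends on $\phi$ only through $S_\phi$. The second identity shows that
$\nabla\theta$ is flat at $x_0$. The first then shows that $\theta(t,x_0)$ is constant, and
we subtract this constant. After reversing and rescaling time, we have on any compact time
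interval $[t_1,t_2]$
\begin{equation}\label{ineq}
 |\Delta\theta-\partial_t\theta|\le C(|\nabla\theta|+|q|),\qquad
 |(\partial_1+i\partial_2)q|=|\nabla\theta| ,
\end{equation}
with $\theta$, $\partial_t\theta$ and $q$ flat at $x_0$, uniformly in $t$.

Take $x_0=0$ and polar coordinates $r=e^s$ and $\alpha$ on an embedded disc
$r<2r_1\le\frac12$. All integrals and norms below are taken with respect to
$ds\,d\alpha\,dt$. Write $\nabla'=(\partial_s,\partial_\alpha)$. For $\tau\ge1$ put
$h=\tau(s-r)$ and $\beta=\partial_sh=\tau(1-r)\ge\tau/2$.

Let $f$ be real, flat at $r=0$, supported in the disc, and zero at $t_1$ and $t_2$. With
$v=e^{-h}f$ we have $e^{-h}r^2(\Delta-\partial_t)f=A+S$, where
\[
 A=2\beta v_s-\tau rv-r^2v_t,\qquad S=v_{ss}+v_{\alpha\alpha}+\beta^2v .
\]
Integration by parts gives
\[
 2\ip AS=\int\big(4\tau rv_s^2+(4\beta^2-1)\tau rv^2+4r^2v_tv_s\big).
\]
Substituting $r^2v_t=2\beta v_s-\tau rv-A$ in the last term, we get
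\[
 2\ip AS=\int\big((4\tau r+8\beta)v_s^2+(4\beta^2+1)\tau rv^2\big)-4\ip A{v_s}.
\]
Since $\|A\|^2-4\ip A{v_s}\ge-4\|v_s\|^2$, it follows that
$\|A+S\|^2\ge\|S\|^2+\tau^3\int rv^2$. We also have
$\int r|\nabla'v|^2=-\ip S{rv}+\int(\beta^2+\frac12)rv^2$. Together these give
\begin{equation}\label{carl1}
 \int e^{-2h}r\big(\tau^3f^2+\tau|\nabla'f|^2\big)\le C\int e^{-2h}r^4|\Delta f-\partial_tf|^2 .
\end{equation}
For complex $f$, the cross term in $\|v_s+(i\partial_\alpha+\beta)v\|^2$ equals
$\tau\int r|v|^2$. Hence
\begin{equation}\label{carl2}
 \tau\int e^{-2h}r|f|^2\le\int e^{-2h}r^2|(\partial_1+i\partial_2)f|^2 .
\end{equation}

Let $\zeta$ be a cutoff on the disc with $\zeta=1$ for $r\le r_1$. Let $\chi(t)=e^{-y}$,
where $y=((t-t_1)(t_2-t))^{-3}$. Apply \eqref{carl1} to $\zeta\chi\theta$ and \eqref{carl2} to
$(x_1+ix_2)\zeta\chi q$, and add. For large $\tau$ the terms coming from \eqref{ineq} are
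absorbed on $r<r_1$. Since $e^{-2h}$ decreases in $r$, we obtain
\[
 \int_{r<r_1}e^{-2h}\chi^2\big(\tau^3r\theta^2+\tau r^3|q|^2\big)
 \le C\int_{r<r_1}e^{-2h}r^4\chi'^2\theta^2+Ce^{-2h(r_1)} .
\]
The integrand on the right is absorbed wherever $Cr^3\chi'^2\le\tau^3\chi^2$. Since
$|\chi'|\le Cy^{4/3}\chi$, everywhere else we have $y\ge c(\tau/r)^{9/8}$. Using
$0\le-h\le2\tau/r$, we find there
\[
 e^{-2h}\chi'^2\le C\exp\big(4\tau/r-c(\tau/r)^{9/8}\big)\le C .
\]
Therefore $\tau\int_{r<r_1}\chi^2r^3|q|^2\le C$ for all large $\tau$. So $q=0$ for $r<r_1$
and $t_1<t<t_2$, and hence for $r<r_1$ and all times.

The set of points at which $q(t)$ is flat for all $t$ is closed, and we have just shown that
it is open. Thus $S_\phi=0$ on $\T$. As $\phi$ has mean zero, $\phi=0$. \epf

\end{document}
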